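\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{Lem}{Lemma}[section]
\newtheorem{Prop}[Lem]{Proposition}
\newtheorem{Thm}[Lem]{Theorem}
\newtheorem{Cor}[Lem]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Lem]{Definition}
\newtheorem{Rem}[Lem]{Remark}

\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\OO}{\mathcal O}
\newcommand{\lra}{\longrightarrow}

\begin{document}
\title{Dense non-archimedean analytic curves\\ on $K3$ surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
J. Morrow and G. Rosso conjectured that Campana's special varieties are characterized, over a non-archimedean field, by the existence of Zariski dense analytic maps from algebraic groups. We prove their conjecture for all $K3$ surfaces. Over $\C_p$, and over any algebraically closed complete non-archimedean field of characteristic zero, every projective $K3$ surface receives an analytic map from the multiplicative group with Zariski dense image. The conjecture follows for all surfaces of Kodaira dimension zero and for Hilbert schemes of points on $K3$ surfaces.
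\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

A complex projective manifold is expected to contain a Zariski dense entire curve exactly when it is \emph{special} in the sense of F. Campana \cite{Ca}. Manifolds of Kodaira dimension zero are special, so $K3$ surfaces are a basic test for this prediction. It was confirmed for elliptic and Kummer surfaces by G. Buzzard and S. Lu \cite{BL}, and the general case follows from the Oka property of $K3$ surfaces, obtained in the recent preprint \cite{O}.

Let now $K$ be an algebraically closed complete non-archimedean field of characteristic zero. Here the affine line is not the right source: W. Cherry proved in \cite{Ch} that every analytic map from $\A^1$ to an abelian variety is constant. In \cite{MR} J. Morrow and G. Rosso allow any connected algebraic group $G$ in its place. They call a variety $X$ \emph{$K$-analytically special} if there is an analytic map with Zariski dense image
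$$f:G\setminus Z\lra X,$$
where $Z$ has codimension at least two, and they conjecture that this property is equivalent to being special. Their evidence includes subvarieties of semi-abelian varieties and surfaces of negative Kodaira dimension.

A $K3$ surface dominated by an abelian surface, such as a Kummer surface, is $K$-analytically special for algebraic reasons. We know of no other $K3$ surface for which the conjecture is verified in the literature. The complex constructions do not carry over, even in the presence of an elliptic fibration, since the exponential has finite radius of convergence.

Our purpose is to settle the conjecture for $K3$ surfaces. The main result (Theorem \ref{main}) says that \emph{every projective $K3$ surface $X$ over $K$ admits an analytic map $\Gm\to X$ with Zariski dense image.} There is no hypothesis on the Picard number, on the reduction of $X$ or on the residue characteristic.

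We start from two cycles of rational curves on $X$ with a component $R$ in common. Each of them deforms to a family of Tate curves. The two-form of $X$ forces both families to move away from $R$ in the same way to leading order, whatever the singularities of the cycles are. This allows us to glue half of the uniformization of one family to half of the uniformization of the other. The resulting curve accumulates on two different elliptic curves, so it is not algebraic.

The rational curves are supplied by a theorem of X. Chen, F. Gounelas and C. Liedtke \cite{CGL}. The smoothing of unions of rational curves to curves of positive genus goes back to \cite{MM}, and it is used in \cite{CG} to construct non-isotrivial families on every $K3$ surface. The gluing step is a rigid analytic version of a simple case of Kodaira's theorem \cite{Ko} on deformations of submanifolds.\\

Here is the plan of the paper.

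The first section fixes the notation and states the results we need on $K3$ surfaces and on the Tate curve.

In the second section we construct the two cycles and smooth them.

The resulting families are uniformized and compared in the third section.

The main theorem is proved in the fourth section.

The last section gives further examples of $K$-analytically special varieties. It also shows that $\Gm$ cannot be replaced by $\A^1$ in the main theorem.

The Appendix contains two lemmas on power series.

\section{Notation and Preliminaries}\label{not}

We collect here some facts on analytic maps, $K3$ surfaces and Tate curves. General references are \cite{BGR} and \cite{S}.\\

The field $K$ is algebraically closed, of characteristic zero, and complete for a non-trivial non-archimedean absolute value. \emph{Analytic} means rigid analytic, and a variety and its analytification are denoted by the same letter. We put
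$$\Delta=\{|s|\leq\varepsilon\},\qquad A=\{|z|=1\}\subset\Gm,$$
where $\varepsilon\in|K^*|$ will be decreased finitely many times. The ring $\OO(\Delta\times A)$ consists of the series $\sum_{j\geq0,\,k\in\Z}a_{jk}s^jz^k$ with $|a_{jk}|\varepsilon^j\to0$, and its norm is $\max|a_{jk}|\varepsilon^j$. We will use two remarks.
\begin{itemize}
\item[a)] A closed analytic subset of $\Delta\times A$ which does not meet $\{0\}\times A$ becomes empty after shrinking $\Delta$. Indeed $1/s$ is analytic on it, hence bounded.
\item[b)] A function $1+sa$ with $a\in\OO(\Delta\times A)$ has an $m$-th root of the same form after shrinking $\Delta$, given by the binomial series.
\end{itemize}

\begin{Def}[\cite{MR}]
A projective variety $Y$ over $K$ is \emph{$K$-analytically special} if there are a connected algebraic group $G$, a closed analytic subset $Z\subset G$ of codimension at least two and an analytic map $G\setminus Z\to Y$ with Zariski dense image.
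\end{Def}

Let $X$ be a projective \emph{$K3$ surface} over $K$ and let $\omega$ be a nowhere vanishing two-form on $X$. A \emph{rational curve} is an integral curve in $X$ with normalization $\PP^1$. Since $X$ is not uniruled, it contains only finitely many rational curves of bounded degree. On the other hand we have:

\begin{Thm}[Theorem A, \cite{CGL}]\label{inf}
A projective $K3$ surface over an algebraically closed field of characteristic zero contains infinitely many rational curves.
\end{Thm}

We also need the standard dimension bound for stable maps.

\begin{Thm}[\cite{MP}, \cite{KT}]\label{dim}
Let $\beta$ be the class of a non-zero effective divisor on $X$. Every irreducible component of the stack $\overline{\mathcal M}_1(X,\beta)$ of stable maps of genus one has dimension at least one.
\end{Thm}

Indeed, this stack carries the reduced perfect obstruction theory, whose virtual dimension is one. The references work over $\C$, which is enough because $X$ is defined over a countable algebraically closed subfield of $K$.\\

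The \emph{Tate curve} is a family of Weierstrass cubics $\mathcal T_q$ with coefficients in $\Z[[q]]$, considered over the disc $|q|<1$ (see Ch.~V, \S3, \cite{S}). The cubic $\mathcal T_0$ is nodal and
$$1/j(\mathcal T_q)=q-744q^2+\cdots\in\Z[[q]].$$
Tate's series define an analytic map from $\{|q|<1\}\times\Gm$ to this family, which sends $z=1$ to the origin. For $q\neq0$ it induces an isomorphism $\Gm/q^{\Z}\cong\mathcal T_q$. For $q=0$ it is an algebraic isomorphism of $\Gm$ onto the smooth locus of $\mathcal T_0$.

\section{Cycles of rational curves}

\subsection{Two cycles}

\begin{Def}
Let $n\geq2$ and let $C=C_1\cup\dots\cup C_n$ be the nodal curve obtained from $n$ copies of $\PP^1$ by identifying $\infty\in C_j$ with $0\in C_{j+1}$, for $j\in\Z/n\Z$. A morphism $\gamma:C\to X$ is a \emph{cycle} if it maps each $C_j$ birationally onto a curve and $\gamma(C_j)\neq\gamma(C_{j+1})$ for all $j$.
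\end{Def}

A cycle is a stable map of genus one. We make no assumption on the singularities of its image.

\begin{Lem}\label{two}
There are two cycles $\gamma_1,\gamma_2$ on $X$ such that:
\begin{itemize}
\item[i)] their restrictions to the first component are the same map $\nu:\PP^1\to X$;
\item[ii)] the image of $\gamma_2$ is not contained in the image of $\gamma_1$.
\end{itemize}
\end{Lem}

\begin{proof}
By a \emph{link} from $x$ to $y$ we mean a morphism $\PP^1\to X$, birational onto its image, which sends $0$ to $x$ and $\infty$ to $y$. The case $x=y$ is allowed.

Let $\rho$ be the rank of $\operatorname{Pic}(X)$ and let $D$ be a union of $\rho+1$ rational curves. There is a non-constant rational function $h$ whose divisor is supported on $D$. The curves on which $h$ is constant have bounded degree. By Theorem \ref{inf}, there are thus infinitely many rational curves not contained in $D$ on which $h$ is not constant. On the normalization of such a curve $h$ has a zero and a pole. These are distinct points, and both lie over $D$ because $h$ is a unit on $X\setminus D$. Hence each of these curves is the image of a link between points of $D$.

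The curve $D$ has finitely many connected components. So we can find links $\nu,\nu_1,\nu_2$, with distinct images not contained in $D$, which all start on the same connected component $D'$ and all end on the same connected component $D''$.

Any two points of a connected component of $D$ are joined by a sequence of links contained in $D$, which we take to be empty if the points coincide. In a shortest such sequence the images of the links are pairwise distinct. We define $\gamma_i$ as follows: run along $\nu$, go from $\nu(\infty)$ to $\nu_i(\infty)$ by a shortest sequence in $D''$, run along $\nu_i$ backwards, and return to $\nu(0)$ by a shortest sequence in $D'$. Consecutive links have different images, so $\gamma_i$ is a cycle. Property i) is clear. Property ii) holds because the image of $\nu_2$ is not a component of the image of $\gamma_1$.
\end{proof}

\subsection{Smoothing}

The following argument is well known, compare \cite{CG}.

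\begin{Prop}\label{smooth}
Let $\gamma:C\to X$ be a cycle. There are a smooth pointed curve $(T,0)$ and a family of stable maps
$$\mathcal C\lra T,\qquad F:\mathcal C\lra X,$$
equal to $\gamma$ over $0$, whose other fibers are smooth curves of genus one. The morphism $F$ is dominant.
\end{Prop}

\begin{proof}
By Theorem \ref{dim} there is a family of stable maps through $\gamma$, over a smooth connected curve $T$, whose moduli map is not constant. After a base change we can assume that the components of the generic fiber are geometrically irreducible.

Suppose that the generic fiber is singular. Its dual graph is obtained from that of $C$ by contracting some, but not all, of the edges, so its components are rational. Let $\mathcal C'$ be an irreducible component of $\mathcal C$. Since $X$ is not uniruled, $F(\mathcal C')$ is an irreducible curve. The fiber of $\mathcal C'$ over $0$ is a connected union of components of $C$, all mapping onto this curve. Adjacent components of $C$ have different images, so this fiber is a single $C_j$.

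It follows that no edge is contracted. Every nearby fiber is then a cycle whose $j$-th component maps onto $\gamma(C_j)$; it does so birationally because its degree is constant in the family. The nodes map to the finite sets $\gamma(C_j)\cap\gamma(C_{j+1})$. There are only finitely many such stable maps, a contradiction.

Hence the generic fiber is smooth, and we can remove from $T$ the points other than $0$ with singular fiber. The surface $\mathcal C$ is irreducible and its image contains two distinct curves, so $F$ is dominant.
\end{proof}

\section{Tate curves and the two-form}

\subsection{Uniformization}

Let $\gamma$ be a cycle, let $\nu$ be its restriction to $C_1$, and let $\mathcal C\to T$ and $F$ be as in Proposition \ref{smooth}.

\begin{Prop}\label{unif}
For $\Delta$ small enough there are an integer $m\geq1$ and analytic maps
$$\tau:\Delta\lra T,\qquad q:\Delta\lra\{|q|<1\},\qquad\Psi:\Delta\times\Gm\lra X,$$
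where $\tau$ and $q$ take the value $0$ exactly at $s=0$, such that:
\begin{itemize}
\item[i)] $\Psi(0,z)=\nu(z)$;
\item[ii)] for $s\neq0$ we have $\Psi(s,q(s)z)=\Psi(s,z)$, and the image of $\Psi(s,\cdot)$ is the irreducible curve $E_s=F(\mathcal C_{\tau(s)})$;
\item[iii)] $\Psi^*\omega=d(s^m)\wedge dz/z$.
\end{itemize}
Moreover, $m$ can be replaced by any of its positive multiples.
\end{Prop}

\begin{proof}
After an \'etale base change, $\mathcal C\to T$ has a section through the point $1\in C_1$. The minimal resolution of $\mathcal C$ is an elliptic surface with a fiber of type $I_N$ over $0$. Contracting the components of this fiber which miss the section gives the Weierstrass model. Therefore, near $0$, the surface
$$\mathcal G=\mathcal C\setminus(C_2\cup\dots\cup C_n)$$
is the relative smooth locus of a family of plane cubics $y^2=x^3+a_4x+a_6$ with nodal central fiber (see Ch.~IV, \S9, \cite{S}). In particular $a_4$ and $a_6$ do not vanish at $0$.

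A local parameter $s$ identifies a neighborhood of $0\in T$ with a disc $\Delta$. The function $1/j$ vanishes at $0$. Inverting the series of section \ref{not}, we find an analytic function $q$ on a smaller disc, vanishing only at $0$, such that $\mathcal T_{q(s)}$ and $\mathcal C_s$ have the same $j$-invariant. Write $\mathcal T_{q(s)}$ as $y^2=x^3+a_4'x+a_6'$. Again $a_4',a_6'$ do not vanish at $0$, and $a_4^3/a_6^2=a_4'^{\,3}/a_6'^{\,2}$. A square root $\lambda$ of $a_6'a_4/(a_6a_4')$ near $0$ satisfies
$$a_4'=\lambda^4a_4,\qquad a_6'=\lambda^6a_6,$$
so the two families of cubics are isomorphic over a small disc.

Tate's uniformization now gives an \'etale map $\Delta\times\Gm\to\mathcal G$. At $s=0$ it is an isomorphism of $\Gm$ onto $C_1\setminus\{0,\infty\}$ which fixes $1$. After replacing $z$ by $1/z$ if necessary, it is the identity. Its composition $\Psi$ with $F$ satisfies i) and ii).

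Write $\Psi^*\omega=g(s,z)\,ds\wedge dz/z$. The function $g$ is not zero, since $F$ is dominant and the characteristic is zero. For $s\neq0$ the map $(s,z)\mapsto(s,q(s)z)$ preserves both $\Psi$ and $ds\wedge dz/z$. Thus $g(s,q(s)z)=g(s,z)$, and the Laurent expansion in $z$ shows that $g$ depends only on $s$.

On a smaller disc $g$ has a primitive which vanishes at $0$, say to order $m$. An $m$-th root of this primitive is a coordinate near $0$, and in this coordinate iii) holds. The last assertion follows from the substitution $s\mapsto s^{m'}$. The map $\tau$ records the base change and these changes of parameter.
\end{proof}

\subsection{Comparison}

We apply Propositions \ref{smooth} and \ref{unif} to the two cycles of Lemma \ref{two}, and we add an index $i=1,2$ to the objects so obtained. We can use the same disc and the same integer $m$ for both. Hence
\begin{equation}\label{norm}
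\Psi_i(0,z)=\nu(z),\qquad\Psi_i^*\omega=ms^{m-1}\,ds\wedge\frac{dz}{z},\qquad i=1,2.
\end{equation}
The next result is the main step of the proof.

\begin{Prop}\label{comp}
After rescaling $z$ and shrinking $\Delta$, there is an automorphism of $\Delta\times A$ of the form
$$\Phi(s,z)=\big(s(1+sa),\ z(1+sb)\big),\qquad a,b\in\OO(\Delta\times A),$$
such that $\Psi_1=\Psi_2\circ\Phi$ on $\Delta\times A$.
\end{Prop}

\begin{proof}
Let $R$ be the image of $\nu$. Choose an affine open subset $U\subset X$ meeting $R$ and functions $x,y\in\OO(U)$ such that:
\begin{itemize}
\item $V=\nu^{-1}(U)$ is contained in $\Gm$ and $\nu:V\to R\cap U$ is an isomorphism;
\item $y$ generates the ideal of $R\cap U$ and $x\circ\nu=z$;
\item the morphism $(x,y):U\to\A^2$ is \'etale.
\end{itemize}
All this holds on a small neighborhood of the generic point of $R$. The complement of $V$ in $\Gm$ is finite, so $V$ contains a circle $|z|=r$. We multiply $z$ and $x$ by a constant so that this circle becomes $A$. This affects neither \eqref{norm} nor Proposition \ref{unif}, ii). By remark a) in section \ref{not} we can assume that $\Psi_i(\Delta\times A)\subset U$.

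Write $\omega=h\,dx\wedge dy$, where $h$ is a unit on $U$, and put $x_i=x\circ\Psi_i$, $y_i=y\circ\Psi_i$. By \eqref{norm}, the function $y_i$ vanishes for $s=0$ but not identically. So we have expansions
$$x_i=z+O(s),\qquad y_i=s^{e_i}\varphi_i(z)+O(s^{e_i+1}),$$
with $e_i\geq1$ and $0\neq\varphi_i\in\OO(A)$. Here $O(s^k)$ denotes an element of the ideal $s^k\OO(\Delta\times A)$. It follows that
$$\Psi_i^*\omega=\Big(-e_i\,h(\nu(z))\,\varphi_i(z)\,s^{e_i-1}+O(s^{e_i})\Big)\,ds\wedge dz.$$
Comparing with \eqref{norm} we obtain $e_i=m$ and
$$\varphi_i(z)=\varphi(z):=-\frac{1}{z\,h(\nu(z))}.$$
Notice that $\varphi$ is a unit on $A$ and that it does not depend on $i$.

For $\Delta$ small, $x_i=z(1+sb_i)$ takes values in $A$, and
$$\frac{y_i}{s^m\varphi(x_i)}=1+O(s).$$
By remark b) we can write this function as $(1+sa_i)^m$. By Lemma \ref{inv},
$$\Theta_i(s,z)=\big(s(1+sa_i),\ z(1+sb_i)\big)$$
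is an automorphism of $\Delta\times A$ once $\Delta$ is small enough. By construction
$$(x,y)\circ\Psi_i\circ\Theta_i^{-1}(s,z)=\big(z,\ s^m\varphi(z)\big).$$
Thus $\Psi_1\circ\Theta_1^{-1}$ and $\Psi_2\circ\Theta_2^{-1}$ are two lifts of the same map through the separated \'etale morphism $U\to\A^2$. The locus where they agree is open and closed, and it contains $\{0\}\times A$. Since $\Delta\times A$ is connected, they are equal. We take $\Phi=\Theta_2^{-1}\circ\Theta_1$, which has the required form by Lemma \ref{inv}.
\end{proof}

Although the two families are so close along $R$, they have no small member in common.

\begin{Lem}\label{diff}
If $\Delta$ is small enough, then $E_{1,s}\neq E_{2,s'}$ for all non-zero $s,s'\in\Delta$.
\end{Lem}

\begin{proof}
Since $\mathcal C_1\to T_1$ is proper, the set
$$\{(t,p)\in T_1\times\mathcal C_2:\ F_2(p)\notin F_1(\mathcal C_{1,t})\}$$
is Zariski open. Its image under the flat morphism $T_1\times\mathcal C_2\to T_1\times T_2$ is Zariski open as well. This image consists of the pairs $(t,t')$ with $F_2(\mathcal C_{2,t'})\not\subset F_1(\mathcal C_{1,t})$. It contains $(0,0)$ by Lemma \ref{two}, ii). Hence it contains $\tau_1(\Delta)\times\tau_2(\Delta)$ when $\Delta$ is small.
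\end{proof}

\section{Dense analytic curves}

\begin{Thm}\label{main}
Let $K$ be an algebraically closed complete non-archimedean field of characteristic zero and let $X$ be a projective $K3$ surface over $K$. There is an analytic map
$$f:\Gm\lra X$$
with Zariski dense image. In particular, $X$ is $K$-analytically special.
\end{Thm}

\begin{proof}
Take $\Delta$ so small that Proposition \ref{comp} and Lemma \ref{diff} hold and that $\|sa\|,\|sb\|<1$. Fix a non-zero point $c\in\Delta$. By Lemma \ref{glue} there are series
$$\alpha_+,\beta_+\in zK\langle z\rangle,\qquad\alpha_-,\beta_-\in K\langle z^{-1}\rangle,$$
of norm less than one, such that
$$\Phi\big(c(1+\alpha_+),\,z(1+\beta_+)\big)=\big(c(1+\alpha_-),\,z(1+\beta_-)\big)\quad\mbox{on }A.$$
We define
$$f(z)=\left\{\begin{array}{ll}
\Psi_1\big(c(1+\alpha_+(z)),\ z(1+\beta_+(z))\big)&\mbox{ if }0<|z|\leq1,\\[1mm]
\Psi_2\big(c(1+\alpha_-(z)),\ z(1+\beta_-(z))\big)&\mbox{ if }|z|\geq1.
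\end{array}\right.$$
The two expressions agree on $A$, because $\Psi_1=\Psi_2\circ\Phi$ on $\Delta\times A$. The two domains form an admissible covering of $\Gm$, so $f$ is an analytic map.

Let $Y$ be the Zariski closure of the image of $f$. It is irreducible, since $\Gm$ is not the union of two proper analytic subsets. We study $f$ at the two ends of $\Gm$.

Let $w\in K^*$ and put
$$z_n=q_1(c)^nw,\qquad s_n=c(1+\alpha_+(z_n)),\qquad n\gg0.$$
Then $z_n\to0$, so that $s_n\to c$ and $\beta_+(z_n)\to0$. The periodicity of $\Psi_1$ gives
$$f(z_n)=\Psi_1\Big(s_n,\ w\,(1+\beta_+(z_n))\,(1+\eta_n)^n\Big),\qquad 1+\eta_n=\frac{q_1(c)}{q_1(s_n)}.$$
We have $\eta_n\to0$, and $|(1+\eta_n)^n-1|\leq|\eta_n|$ as soon as $|\eta_n|\leq1$. Therefore $f(z_n)$ converges to $\Psi_1(c,w)$ in $X(K)$. The set $Y(K)$ is closed and $w$ is arbitrary, so $Y$ contains $E_{1,c}$.

Similarly, put $c'=c(1+\alpha_-(\infty))$, a non-zero point of $\Delta$. The same computation shows that
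$$\lim_{n\to\infty}f\big(q_2(c')^{-n}w\big)=\Psi_2\big(c',\ w(1+\beta_-(\infty))\big),$$
so $Y$ contains $E_{2,c'}$.

By Lemma \ref{diff} the irreducible variety $Y$ contains two distinct curves. Hence $Y=X$.
\end{proof}

\begin{Rem}\ \\
i) Gluing $\Delta\times\{|z|\leq1\}$ to $\Delta\times\{|z^{-1}|\leq1\}$ by $\Phi$ gives an analytic surface, in which $s=0$ is a projective line with trivial normal bundle. The maps $\Psi_1,\Psi_2$ define a map from this surface to $X$, outside the discs $z=0$ and $z=\infty$. The map $f$ is its restriction to a deformation of that line.\\
ii) The proof uses only finitely many algebraic data and roots of constants. So if $X$ is defined over a finite extension of $\Q_p$, then $f$ can be defined over a finite extension of $\Q_p$ too.
\end{Rem}

\section{Examples}

\subsection{Varieties dominated by $K3$ surfaces}

\begin{Lem}\label{dom}
Let $G$ be a connected algebraic group and let $f:G\to W$ be an analytic map with Zariski dense image to a smooth projective variety. Let $\pi:W\dashrightarrow Y$ be a dominant rational map to a projective variety. Then $\pi\circ f$ extends to the complement of a closed analytic subset of codimension at least two in $G$, and its image is Zariski dense.
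\end{Lem}

\begin{proof}
The map $\pi$ is given by sections of a line bundle on $W$, whose pull-backs to $G$ are not all zero. Since $G$ is smooth, we can divide them by their common divisor of zeros. The remaining base locus has codimension at least two. If the image of $\pi\circ f$ were not dense, then $f$ would map to a proper closed subset of $W$.
\end{proof}

\begin{Cor}
Every smooth projective surface $S$ of Kodaira dimension zero over $K$ is $K$-analytically special. If the irregularity of $S$ is zero, there is an analytic map $\Gm\to S$ with Zariski dense image.
\end{Cor}

\begin{proof}
If the irregularity is zero, then $S$ is birational to a $K3$ or to an Enriques surface, hence it is rationally dominated by a $K3$ surface. We apply Theorem \ref{main} and Lemma \ref{dom}, noting that a subset of codimension two in $\Gm$ is empty. Otherwise $S$ is birational to an abelian or to a bielliptic surface. In this case we apply Lemma \ref{dom} to the identity of an abelian surface which dominates $S$.
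\end{proof}

\begin{Cor}
Let $X$ be a projective $K3$ surface over $K$ and let $n\geq1$. Every projective variety birational to the Hilbert scheme $X^{[n]}$ is $K$-analytically special.
\end{Cor}

\begin{proof}
The $n$-th power $\Gm^n\to X^n$ of the map in Theorem \ref{main} has Zariski dense image, and there is a dominant rational map $X^n\dashrightarrow X^{[n]}$.
\end{proof}

\subsection{Constant $K3$ surfaces}

Let $k$ be an algebraically closed field of characteristic zero and let $K$ be the completion of $\bigcup_nk((t^{1/n}))$. Analytic maps to varieties defined over $k$ are studied in \cite{JV}. The following result shows that, for such $K3$ surfaces, the group $\Gm$ in Theorem \ref{main} cannot be replaced by the affine line.

\begin{Prop}
Let $X_0$ be a projective $K3$ surface over $k$ and let $X=X_0\otimes_kK$. The image of a non-constant analytic map $f:\A^1\to X$ is contained in a rational curve.
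\end{Prop}

\begin{proof}
Embed $X_0$ in $\PP^N_k$ and write $f=(f_0:\dots:f_N)$, where the $f_i$ are entire functions without common zeros. Let $\mathcal M$ be the fraction field of the ring of entire functions. We regard $f$ as an $\mathcal M$-point of $X_0$. The Gauss norm of a disc in $\A^1$ is an absolute value on $\mathcal M$ which is trivial on $k$, so it has a center on $X_0$. We write $|\cdot|_r$ for the Gauss norm of the disc $|z|\leq r$.

We first choose the coordinate $z$. A bounded entire function is constant, so $f(K)$ is not contained in one residue class. Take $z_0,z_1\in K$ such that $f(z_0),f(z_1)$ have different reductions in $X_0(k)$. The center of the Gauss norm of the smallest disc containing $z_0$ and $z_1$ differs from one of these reductions, say that of $f(z_0)$. We can assume that $z_0=0$ and that this reduction is $(1:0:\dots:0)$. The function
$$r\longmapsto\max_{i\geq1}|f_i/f_0|_r$$
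is continuous and piecewise monomial. It is less than $1$ for small $r$ and at least $1$ for $r=|z_1|$. Rescale $z$ so that it first takes the value $1$ at $r=1$. Then all $f_i/f_0$ have a reduction in the residue field $k(z)$ of $|\cdot|_1$, and one of these reductions is non-zero and vanishes at the origin. Hence the center of $|\cdot|_1$ is the generic point of a curve $R\subset X_0$, which is rational by L\"uroth's theorem.

Consider on $\mathcal M$ the $k$-derivations $\delta=t\,\partial/\partial t$, acting on the coefficients, and $\theta=z\,\partial/\partial z$. Neither of them increases any of the norms $|\cdot|_r$. Let $\omega$ be a non-zero two-form on $X_0$ and let $g\in\mathcal M$ be the value of $f^*\omega$ on $(\delta,\theta)$. If $\omega=h\,dx\wedge dy$ on an affine open subset of $X_0$ with \'etale coordinates $x,y$, then
$$g=h\,(\delta x\,\theta y-\theta x\,\delta y),$$
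where $h,x,y$ stand for their pull-backs to $\mathcal M$.

Both derivations preserve the localization of the ring of entire functions at any point of $K$. Choosing the open subset around the image of such a point, we see that $g$ has no poles and that $g(0)=0$. Choosing it around the center of $|\cdot|_r$, we see that $|g|_r\leq1$ for all $r$. Therefore $g=0$.

Now take for $y$ a local equation of $R$ at its generic point, and for $x$ a function which is not constant on $R$. Suppose that the pull-back of $y$ is not zero. Then it equals $t^ew$ with $e\in\Q$, $e>0$ and $|w|_1=1$. The derivation $\delta$ induces zero on $k(z)$, so the reduction of $t^{-e}g/h$ is
$$-e\,\bar w\,\theta\bar x\neq0.$$
This contradicts $g=0$. Hence $f$ maps to $R$.
\end{proof}

\appendix
\section{Power series}

Let $a,b\in\OO(\Delta\times A)$ and consider the map
\begin{equation}\label{form}
\Phi(s,z)=\big(s(1+sa),\ z(1+sb)\big).
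\end{equation}
We assume that $\|sa\|,\|sb\|\leq\kappa$ for some $0<\kappa<1$. This can always be achieved by shrinking $\Delta$.

\begin{Lem}\label{inv}
The map $\Phi$ is an automorphism of $\Delta\times A$ which preserves $|s|$. Inverses and compositions of such automorphisms are again of the form \eqref{form}.
\end{Lem}

\begin{proof}
The map preserves $|s|$ and $|z|$, so it sends $\Delta\times A$ to itself. For a monomial $e=s^jz^k$ we have $\|\Phi^*e-e\|\leq\kappa\|e\|$. Hence the operator $\Phi^*-\mathrm{id}$ has norm less than one and $\Phi^*$ is invertible.

An automorphism is of the form \eqref{form} exactly when it fixes $s$ modulo $s^2$ and fixes $z$ modulo $s$. Since $\Phi^*s$ is $s$ times a unit, these conditions pass to inverses and compositions.
\end{proof}

As usual, $K\langle z\rangle$ denotes the ring of power series which converge for $|z|\leq1$.

\begin{Lem}\label{glue}
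Let $c\in\Delta$. There are $\alpha_+,\beta_+\in zK\langle z\rangle$ and $\alpha_-,\beta_-\in K\langle z^{-1}\rangle$, of norm at most $\kappa$, such that
$$\Phi\big(c(1+\alpha_+),\,z(1+\beta_+)\big)=\big(c(1+\alpha_-),\,z(1+\beta_-)\big)\quad\mbox{on }A.$$
\end{Lem}

\begin{proof}
Let $B$ be the closed ball of radius $\kappa$ in the Banach space $\OO(A)^2$, with the maximum norm. For $u=(\alpha,\beta)\in B$ define
$$P_u:A\lra\Delta\times A,\qquad z\longmapsto\big(c(1+\alpha(z)),\ z(1+\beta(z))\big).$$
For every $e\in\OO(\Delta\times A)$ and $u,u'\in B$ we have
$$\|P_u^*e\|\leq\|e\|,\qquad\|P_u^*e-P_{u'}^*e\|\leq\|e\|\,\|u-u'\|,$$
as one checks on monomials. Put
$$N(u)=\big((1+\alpha)P_u^*(sa),\ (1+\beta)P_u^*(sb)\big).$$
Then $N$ maps $B$ to itself, it is $\kappa$-Lipschitz, and
$$\Phi\circ P_u=P_{u+N(u)}.$$

Let $\pi$ be the projection of $\OO(A)^2$ which keeps the strictly positive powers of $z$. It has norm one, so the map $u\mapsto-\pi N(u)$ is a contraction of $B$. Its fixed point $u_+$ involves only strictly positive powers of $z$. The element
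$$u_-=u_++N(u_+)=(1-\pi)N(u_+)\in B$$
involves only non-positive powers. Since $\Phi\circ P_{u_+}=P_{u_-}$, the pairs $(\alpha_\pm,\beta_\pm)=u_\pm$ have the required properties.
\end{proof}

\end{document}
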